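\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\M}{\mathsf{M}}

\title{Large Independent Sets in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Four Color Theorem, a planar graph on $n$ vertices has an independent set of size at least $n/4$, and infinitely many planar graphs have no larger one. We show that whether a planar graph has an independent set of size at least $(n+k)/4$ can be decided in time $2^{O(k)}n+O(n^6)$. Hence this problem is fixed-parameter tractable. Previously, no polynomial-time algorithm was known even for $k=1$. The algorithm rests on a structural result: a connected $\alpha$-critical plane graph with independence number $(n+k)/4$ has tree-width $O(k+1)$, and each of its faces has at most $3k+4$ vertices.
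\end{abstract}

\noindent\textbf{AMS subject classifications:} 68Q27, 68R10, 05C69, 05C10.

\section{Introduction}

The largest color class of a $4$-coloring~\cite{AH,RSST} shows that every $n$-vertex planar graph $G$ satisfies $\alpha(G)\ge n/4$. Equality holds, for instance, when $V(G)$ can be partitioned into copies of $K_4$, of the square antiprism and of the icosahedron. Since computing $\alpha$ is $\mathsf{NP}$-hard for planar graphs, it is natural to ask whether one can at least recognize the graphs that are close to this bound.

The problem {\sc Planar Independent Set Above Tight Lower Bound} asks whether $\alpha(G)\ge(n+k)/4$, with $k$ as the parameter. Its complexity is a long-standing question in parameterization above guaranteed values. It was posed by Niedermeier~\cite{Nie} and restated many times, for example in~\cite{MRS,DM,DL,GM}. Even the existence of a polynomial-time test for $\alpha(G)>n/4$ has remained open. Dvo\v{r}\'ak and Mnich~\cite{DM} solved the analogue for triangle-free planar graphs, where the bound is $n/3$, by showing that large tree-width forces a large independent set. They also pointed out that this implication fails for general planar graphs.

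Our main result settles the original problem.

\begin{theorem}\label{thm:main}
Given a planar graph $G$ on $n$ vertices and an integer $k\ge0$, one can decide in time $2^{O(k)}n+O(n^6)$ whether $\alpha(G)\ge(n+k)/4$.
\end{theorem}

The \emph{excess} of a graph is $\ex(G)=4\alpha(G)-|V(G)|$. A nonempty graph is \emph{prime} if its vertices cannot be partitioned into nonempty sets $A$ and $B$ with $\alpha(G)=\alpha(G[A])+\alpha(G[B])$. Every connected $\alpha$-critical graph is prime. We show that the implication of Dvo\v{r}\'ak and Mnich does hold for prime graphs.

\begin{theorem}\label{thm:tw}
There is a constant $c$ such that every prime planar graph $G$ has tree-width at most $c(\ex(G)+1)$.
\end{theorem}

Given this theorem, the algorithm is short. It repeatedly removes pieces of constant tree-width that have at most four attachments and can be solved independently of the rest. If the remaining graph has tree-width $O(k)$, it uses dynamic programming, and otherwise it answers ``yes''.

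The proof of Theorem~\ref{thm:tw} also bounds the sizes of faces.

\begin{theorem}\label{thm:face}
Every face of a prime plane graph $G$ is incident with at most $3\ex(G)+4$ vertices.
\end{theorem}

The square antiprism attains this bound. The proofs use the Four Color Theorem only through the inequality $\ex(G)\ge0$, and they involve no further computer search.

\subsection{Organization and proof outline}

We dismantle a plane graph from its outer face, demanding an excess of $1/3$ from each outer vertex. At this rate, deleting an outer vertex of degree $6$ is free, and removing one of degree $3$ together with its neighbors makes a profit. The difficulty is that the graph may cease to be prime. Sections~\ref{sec:states} and~\ref{sec:red} show how to account for the pieces into which it then falls.

In Section~\ref{sec:good} we prove that one can always continue without a loss. Moreover, when the outer face is long, one can either make a profit or avoid increasing the excess. The boundary therefore stays short throughout, and in Section~\ref{sec:proofs} we turn the process into a tree decomposition. Section~\ref{sec:alg} gives the algorithm.

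\subsection{Related Work}

On the combinatorial side, Albertson~\cite{Alb} and Cranston and Rabern~\cite{CR} proved the bounds $2n/9$ and $3n/13$ without the Four Color Theorem. Contracting neighborhoods, as we do, is central to their proofs. Lov\'asz~\cite{Lov} described the $\alpha$-critical graphs with $n-2\alpha$ bounded, and Dvo\v{r}\'ak and Venters~\cite{DV} described the triangle-free planar graphs with $3\alpha-n$ bounded. Planar graphs that are critical for fractional chromatic number $4$ are studied in~\cite{GKLT,Zhou}. Our induction along the outer face is in the spirit of Thomassen~\cite{Tho}. The idea of bounding a subgraph by applying induction to a contraction resembles the potential method of Kostochka and Yancey~\cite{KY}.

On the algorithmic side, Mnich~\cite{Mni} solved the problem for planar graphs of maximum degree three. Dvo\v{r}\'ak and Lidick\'y~\cite{DL} treated the corresponding problem for graphs of bounded degree. See Gutin and Mnich~\cite{GM} for a survey.

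\subsection{Preliminaries}

Graphs are finite and simple, and parallel edges are merged after contractions. For $X\subseteq V(G)$ we write $\alpha(X)$ and $\ex(X)$ for the parameters of $G[X]$, and we call $X$ connected if $G[X]$ is. The set of neighbors of $X$ outside $X$ is $N(X)$, and $N[v]=N(v)\cup\{v\}$. The number of outer vertices of a plane graph $G$ is $\ell(G)$. A \emph{near-triangulation} is a plane graph whose outer face is bounded by a cycle and whose inner faces are triangles. It has $3|V(G)|-3-\ell(G)$ edges.

A partition of $V(G)$ is \emph{additive} if the independence numbers of its parts sum to $\alpha(G)$. Then their excesses sum to $\ex(G)$. A set is \emph{additive} if it forms an additive partition with its complement. Additivity is preserved by merging parts, and by refining a part additively, for example into its components.

A \emph{crown} is a nonempty set $Z$ such that some maximum independent set of $G[Z]$ has no neighbor outside $Z$. Crowns are additive, as observed by Nemhauser and Trotter~\cite{NT}, and components of crowns are crowns. We also need a standard fact on clique cutsets.

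\begin{proposition}\label{prop:clique}
If $K$ is a clique and $A$ is a union of components of $G-K$, then $A\cup K'$ is additive for some $K'\subseteq K$.
\end{proposition}
\begin{proof}
Let $K'=\{v\in K:\alpha(A\cup\{v\})=\alpha(A)\}$. Then $\alpha(A\cup K')=\alpha(A)$. An independent set of $G-(A\cup K')$ contains at most one vertex of $K$, so it extends by $\alpha(A)$ vertices of $A$.
\end{proof}

\section{States}\label{sec:states}

We work with a version of primeness relative to the outer face. A \emph{state} is a nonempty plane graph such that
\begin{itemize}
\item[(S1)] every additive set contains all or none of the outer vertices, and
\item[(S2)] every crown contains an outer vertex.
\end{itemize}
Prime plane graphs are states. A state is connected, and each of its crowns contains all outer vertices. By Proposition~\ref{prop:clique}, the outer face of a state with at least three vertices is bounded by a chordless cycle. The \emph{slack} of a state is
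\[\sigma(G)=3\ex(G)+4-\ell(G).\]
We will prove that it is never negative.

A set $Y$ of vertices of a plane graph is \emph{solid} if all other vertices lie in the outer face of the subgraph induced by $Y$. The \emph{hull} of a connected set is obtained by adding all vertices drawn in its inner faces. The hull of an additive set is additive, and the hull of a crown is a crown.

\begin{lemma}\label{lem:pos}
A nonempty solid set $Y$ with $\ex(Y)=0$ is a crown. Hence, in a state, every nonempty solid set that misses an outer vertex has positive excess.
\end{lemma}
\begin{proof}
Add to the subgraph induced by $Y$ a vertex adjacent to all its outer vertices. The result is planar, so it has an independent set larger than $|Y|/4=\alpha(Y)$. This set contains the new vertex, and its other vertices show that $Y$ is a crown.
\end{proof}

\begin{lemma}\label{lem:part}
Let $J$ be a plane graph satisfying {\rm(S2)}. Every outer vertex $v$ lies in a solid additive set that induces a state. Consequently, $J$ has an additive partition into solid sets that induce states.
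\end{lemma}
\begin{proof}
Let $Y$ be a minimal connected solid additive set containing $v$. Suppose an additive subset of $J[Y]$ contains $v$ and misses an outer vertex of $J[Y]$. Then the hull of its component containing $v$ contradicts minimality. Thus (S1) holds. A crown of $J[Y]$ without outer vertices of $J[Y]$ would be a crown of $J$, so (S2) holds as well. In the same way $J-Y$ satisfies (S2), and we can repeat the argument.
\end{proof}

The next lemma lets us split a graph without paying the constant $4$ in the definition of slack for every piece.

\begin{lemma}\label{lem:peel}
Let $J$ be a plane graph with an outer vertex $w$ that belongs to every crown, and let $X=V(J)\setminus\{w\}$. Then $X$ has an additive partition $Y_1,\dots,Y_s$, and there are states $J_i$ consisting of $J[Y_i]$ and one more outer vertex, such that
\[\ex(J_i)=\ex(Y_i)-1\qquad\text{and}\qquad\sum_i\sigma(J_i)\le3\ex(X)-(\ell(J)-1).\]
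Outer vertices of $J$ in $X$ remain outer, and no vertex of $X$ increases its degree.
\end{lemma}
\begin{proof}
Assume $X\ne\emptyset$. Since $X$ is not a crown, $\alpha(J)=\alpha(X)$. Let $Y_1\cup\{w\}$ be the set given by Lemma~\ref{lem:part}, and let $J_1$ be the state it induces. Then
\[\alpha(X)=\alpha(J_1)+\alpha(X\setminus Y_1)\ge\alpha(Y_1)+\alpha(X\setminus Y_1)\ge\alpha(X).\]
So $Y_1$ is nonempty and additive in $J[X]$, and $\ex(J_1)=\ex(Y_1)-1$. If $Y_1$ contains $j$ outer vertices of $J$, then $\sigma(J_1)\le3(\ex(Y_1)-1)+4-(j+1)=3\ex(Y_1)-j$. Contract $J_1$ into $w$ and apply induction.
\end{proof}

We call this procedure \emph{peeling}. For a set $X$ in a state $H$, let $\gamma_H(X)$ be $3\ex(X)$ minus the number of outer vertices of $H$ in $X$. Suppose the complement of $X$ is connected and contains an outer vertex. Contracting it to a vertex $w$ gives a graph $X^+$ to which Lemma~\ref{lem:peel} applies. Thus peeling $X$ yields states of total slack at most $\gamma_H(X)$.

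\section{Reductions}\label{sec:red}

A state is \emph{smaller} than another if it has fewer vertices, or equally many vertices and more edges. A \emph{reduction} replaces a state $G$ by a possibly empty list of smaller states $G_1,\dots,G_s$, its \emph{members}. It has \emph{gain} $g$ and \emph{height} $h$, or \emph{type} $(g,h)$, if
\[\sum_i\sigma(G_i)\le\sigma(G)-g\qquad\text{and}\qquad\sum_i(\ex(G_i)+1)\le\ex(G)+1+h.\]
When a member is reduced further, gains and heights add. Sometimes we set aside a solid set with no outer vertex of $G$, and use only the value of its excess. Such a set is a \emph{scrap} of the reduction.

A \emph{corner} is an outer vertex of degree at most $3$.

\begin{lemma}\label{lem:corner}
A state with $j\ge1$ pairwise nonadjacent corners has a reduction of type $(j,-j)$.
\end{lemma}
\begin{proof}
For a corner $b$, the set $N[b]$ has at most four vertices, at most three of them outer. So its complement $X$ has $\ex(X)\le\ex(G)$ and $\gamma_G(X)\le\sigma(G)-1$. Peel $X$. The other corners are corners of the members, so we can continue.
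\end{proof}

A set $W$ \emph{splits} a state $H$ if some additive set of $H-W$ contains some but not all vertices of $N(W)$.

\begin{lemma}\label{lem:del}
Let $H$ be a state with set $C$ of outer vertices. Let $W$ be a connected set that meets $C$ and misses at least three vertices of $C$. Let $I\subseteq W$ be independent with $N(I)\subseteq W$, and let $e=|W|-4|I|$.
\begin{itemize}
\item[(a)] If $W$ splits $H$, then $H-W$ has an additive partition into nonempty sets $P$ and $Q$ with $P\cup W$ and $Q\cup W$ connected. If $H-W$ is connected, then so are $P$ and $Q$. Peeling them gives a reduction of type $(4-3e-|W\cap C|,\,e-1)$ with at least two members.
\item[(b)] Otherwise, $H$ has a reduction of type $(|N(W)\setminus C|-|W\cap C|-3e,\,e)$ in which one member is an induced subgraph of $H-W$ containing $N(W)$.
\item[(c)] If in {\rm(b)} $H$ is a near-triangulation, then so is $H-W$, and the gain equals $m-3|W|-3e$, where $m$ is the number of edges meeting $W$. If $H-W$ is not a state, then there are at least two members and the gain is larger by one.
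\end{itemize}
Corners of $H$ outside $W$ are corners of members. In {\rm(b)}, so are the corners of $H-W$.
\end{lemma}
\begin{proof}
Note that $\ex(H-W)\le\ex(H)+e$.

(a) Take a connected additive set $Y$ containing some but not all of $N(W)$. Let $Q$ be a component of $H-W-Y$ meeting $N(W)$, and let $P$ be the rest of $H-W$.

(b) Apply Lemma~\ref{lem:part} to $H-W$ and a vertex of $N(W)$. The resulting set $Y$ contains $N(W)$. Take $H[Y]$ as a member and peel $V(H)\setminus(W\cup Y)$.

(c) If $H-W$ were not $2$-connected, Proposition~\ref{prop:clique} would show that $W$ splits $H$. So $H-W$ is a near-triangulation, and $\ell(H-W)-\ell(H)=m-3|W|$. Suppose that $H[Y]\ne H-W$ and that all outer vertices of $H[Y]$ are outer in $H-W$. Then a clique of at most two vertices of $Y$ separates $W$ from an outer vertex of $H$ outside $Y$, contrary to Proposition~\ref{prop:clique} and (S1). Hence $H[Y]$ has an additional outer vertex.
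\end{proof}

\begin{lemma}\label{lem:444}
Suppose a state with at least four outer vertices has three consecutive outer vertices of degree at most $4$. Then it has a reduction of gain $0$ in which all members have smaller excess.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:corner}, assume that the degrees are $4$. Delete the middle vertex. If it splits the state, we get type $(0,0)$ with at least two members. Otherwise we get type $(-2,1)$ and two nonadjacent corners.
\end{proof}

Only the following reductions act away from the outer face.

\begin{lemma}\label{lem:inner}
Let $G$ be a state with $\ell(G)\ge5$ such that all smaller states have nonnegative slack. Then $G$ has a reduction of type $(0,0)$ in each of the following cases.
\begin{itemize}
\item[(a)] Some inner face is not a triangle.
\item[(b)] There is a set $P$ with $\ex(P)=1$ and $|P|>3$, containing at most two outer vertices, such that $G-P$ is connected.
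\end{itemize}
\end{lemma}
\begin{proof}
Let $C$ be the set of outer vertices. We first construct a plane graph $G'$ with $\ex(G')\le\ex(G)$ by turning a set $K$ into a clique.

In case (a), let $K$ consist of two nonadjacent vertices of the face, and join them to get $G'$. Let $W$ consist of an auxiliary vertex drawn in the face and adjacent to both. It serves only to define connectivity and contractions.

In case (b), we may assume that $G$ is a near-triangulation. By Lemmas~\ref{lem:pos} and~\ref{lem:part}, $P$ induces a state. Its outer cycle $R$ has length at most $7$. Let $U$ be obtained from $R$ by omitting one vertex if $|R|\le4$, and two consecutive vertices otherwise.

We claim that some maximum independent set of $G[P]$ avoids $U$. If not, adding to $G[P]$ a vertex $w$ adjacent to $U$ gives a graph of excess $0$. As in the proof of Lemma~\ref{lem:peel}, it contains a state on a set $Y\cup\{w\}$, where $Y$ is additive in $G[P]$ and $\ex(Y)\ge1$. By Lemma~\ref{lem:pos}, $Y=P$. This state has excess $0$, and it has either five outer vertices, or four and a corner. Both are impossible, which proves the claim.

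Call $v\in R$ \emph{usable} if some maximum independent set of $G[P]$ meets $R$ exactly in $v$. As $P$ is not a crown, every edge of $R$ has a usable end, and all vertices of $R$ are usable if $|R|\le4$. If $P$ has two vertices in $C$, they are consecutive on $R$. So there is a set $K$ of three usable vertices such that $W=P\setminus K$ has at most one vertex in $C$. Since $R$ is chordless, $W$ is connected and adjacent to every vertex of $K$. Let $G'$ be the minor of $G$ obtained from $G-W$ by making $K$ a triangle. Every independent set of $G'$ extends to one of $G$ by $\alpha(P)-1=|W|/4$ vertices. Hence $\ex(G')\le\ex(G)$.

In both cases, let $Z$ be a maximal additive set of $G'$ such that $Z\cap C=\emptyset$ and $W\cup Z$ is connected. Let $G''=G'-Z$. By maximality, every connected additive set of $G''$ adjacent to $W\cup Z$ meets $C$. A crown of $G''$ not adjacent to $W\cup Z$ is a crown of $G$. So all crowns of $G''$ meet $C$, and in particular $G''$ is connected.

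Let $Y$ be a minimal connected solid additive set of $G''$, adjacent to $W\cup Z$, such that $Q=V(G'')\setminus Y$ has the same independence number in $G$ as in $G'$. Then $G''[Y]$ satisfies (S2). Suppose an additive partition violates (S1). Among the components of its parts that are adjacent to $W\cup Z$, take one with the most vertices of $K$. No other component contains a new edge, so its hull contradicts minimality. Thus $G''[Y]$ is a state.

Take $G''[Y]$ as a member, and peel $Q$ after contracting $W\cup Z\cup Y$ in $G$. The sets $Z\setminus K$ and, in case (b), $W\setminus C$ are scraps. This gives type $(0,0)$ if $W\cap C=\emptyset$. If $W$ contains a vertex of $C$, then $G''[Y]$ has an outer vertex not in $C$ or a corner, which restores the lost unit of gain.
\end{proof}

\section{Existence of Good Reductions}\label{sec:good}

A reduction of $G$ is \emph{good} if its gain is nonnegative and, provided that $\ell(G)\ge100$, every member $G'$ satisfies $\sigma(G')<\sigma(G)$ or $\ex(G')\le\ex(G)$.

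\begin{theorem}\label{thm:good}
Let $G$ be a state with $\ell(G)\ge5$ such that all smaller states have nonnegative slack. Then $G$ has a good reduction.
\end{theorem}

Throughout this section, $G$ is a counterexample. It has no reduction of positive gain, none of type $(0,0)$, and none of type $(0,1)$ with at least two members. By Lemma~\ref{lem:inner}(a), it is a near-triangulation. Let $C$ be its outer cycle, let $d(v)$ denote the degree of $v$ in $G$, and let $\gamma=\gamma_G$.

\subsection{Positions}

We use three \emph{steps} on a near-triangulated state $H$. Here $z$ is an outer vertex, $b$ is an outer vertex of degree $3$, and $\Sigma$ is the sum of the degrees of the neighbors of $b$ in $H$. The types come from Lemmas~\ref{lem:corner} and~\ref{lem:del}.
\begin{center}
\begin{tabular}{llll}
step & result & type & type if the step splits $H$\\\hline
$\D(z)$ & $H-z$ & $(\deg_H z-6,\ 1)$ & $(0,0)$\\
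$\T(b)$ & $H-N[b]$ & $(\Sigma-14,\ 0)$ & $(1,-1)$\\
$\M(b)$ & $N[b]$ merged into a vertex of degree $\Sigma-9$ & $(1,-1)$ & $(1,-1)$
\end{tabular}
\end{center}
A step \emph{succeeds} if it does not split $H$ and its result is a state. In every other case the reduction has at least two members. If $\D$ or $\T$ neither succeeds nor splits, we say that it \emph{sheds}, and its gain is larger by one.

A \emph{$(g,h)$-position} is a state obtained from $G$ by successful steps of total type $(g,h)$. It is \emph{plain} if it contains no merged vertex. Positions are near-triangulations with chordless outer cycles. This excludes unintended adjacencies when we compute degrees in them below.

If a step splits a position $H$, the parts $P$ and $Q$ are connected and have positive excess. Their outer vertices form two paths, possibly empty, that start on the two sides of the deleted set. If the total type is $(g,h)$, then
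\begin{equation}\label{eq:split}
\sigma(G)\ge g+\gamma_H(P)+\gamma_H(Q),\qquad\ex(P)+\ex(Q)\le\ex(G)+h+1.
\end{equation}
A part with three outer vertices is not a triangle. So Lemma~\ref{lem:inner}(b) gives the following.
\begin{itemize}
\item[(P)] If a part without merged vertices has excess $1$ and three outer vertices, then all three lie in $C$.
\end{itemize}

The graph $G$ has no corner. The step $\D(z)$ gives a good reduction if $d(z)\ge7$. Together with Lemma~\ref{lem:corner}, it also does so if $d(z)\ge5$ and $z$ has an outer neighbor of degree $4$. By Lemma~\ref{lem:444}, not all outer degrees are $4$. Hence \emph{all outer vertices have degree $5$ or $6$}, and all have degree $5$ if $\ell(G)<100$.

For $z\in C$, the step $\D(z)$ can neither split nor shed, so $G-z$ is a position. Therefore each inner neighbor of $z$ is either \emph{shared}, meaning that it forms a face with $z$ and a consecutive outer vertex, or \emph{private}, meaning that it has no other outer neighbor. All these vertices have degree at least $5$, since $G-z$ has no corner.

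Deleting an outer vertex of degree $6$ from a $(0,1)$-position always succeeds, and the result has no corner. In particular, $C$ has no three consecutive vertices of degrees $6,5,6$.

\subsection{Reserves}

Deleting a vertex of degree $5$ loses one unit, which we must recover even if the next step splits. A set $X\subseteq V(G)$ has \emph{reserve} $j$ if peeling, reducing corners, and setting aside scraps or a bounded number of vertices turn it into states of total slack at most $\gamma(X)-j$. These states have excess less than $\ex(X)$. A nonempty solid set disjoint from $C$ has reserve $3$, as a scrap.

For the next lemma and Lemma~\ref{lem:end2}, let $X$ be a connected set whose complement is connected and contains at least two outer vertices. Let $c\in X$ and $y\notin X$ be consecutive on $C$, and let $u$ be their shared neighbor. Let $t$ and $t'$ be the third vertices of the other faces on the edges $cu$ and $yu$, respectively.

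\begin{lemma}\label{lem:end1}
If $c$ has at most two neighbors in $X$, or if $u\in X$, then $X$ has reserve $1$. If $u,t'\in X$, then $X$ has reserve $2$.
\end{lemma}
\begin{proof}
In the first case $c$ is a corner of $X^+$. Otherwise, omit the edges from $y$ to $X$ when forming $X^+$. This makes $u$ outer, and also $t'$ if $t'\in X$. A crown avoiding $w$ would be a crown of the state $G-y$ missing an outer vertex. So we can peel.
\end{proof}

\begin{lemma}\label{lem:shared}
If $s$ is a shared neighbor of $x\in C$, then $s$ does not split $G-x$.
\end{lemma}
\begin{proof}
This is clear if $d(x)=6$. Let $d(x)=5$, and suppose the parts are $P$ and $Q$. We have
\begin{equation}\label{eq:three}
\sigma(G)\ge\gamma(P)+\gamma(Q)-3,\qquad\ex(P)+\ex(Q)\le\ex(G)+2,
\end{equation}
so a total reserve of $3$ gives a good reduction. Hence both parts meet $C$. One of them, say $Q$, then contains the other two inner neighbors of $x$, and has reserve $2$.

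Let $c\in P$ and $y\in Q$ be consecutive on $C$, with shared neighbor $u$. By Lemma~\ref{lem:end1}, $u\in Q$, and $c$ has at least two inner neighbors in $P$. Form $J$ like $Q^+$, but omit $cy$ and the edges from $x$ to $Q$. Three vertices of $Q\setminus C$ are outer in $J$.

Suppose that $\alpha(J)=\alpha(Q)$. Then the first step of the peeling is valid, and gives a state on a set $Y\cup\{w\}$. If $Y\cap C=\emptyset$, then $Q$ has reserve $3$, with $Y$ as a scrap. Otherwise, by planarity, no component of $Q\setminus Y$ contains both $y$ and a neighbor of $x$. After contracting $Y$ into $w$, a connected crown avoiding $w$ would thus be a crown of $G-x$ or of $G-c$. So the peeling can be completed, and again $Q$ has reserve $3$.

Hence $\alpha(J)>\alpha(Q)$. Then some maximum independent set of $G[Q]$ has no neighbor in $R=(P\setminus\{c\})\cup\{s\}$. It follows that $\ex(Q)+\ex(R)\le\ex(G)+2$ and $\sigma(G)\ge\gamma(Q)+\gamma(R)-4$. Peeling $R$ in the state $G-c$ shows that it has reserve $2$. So does $Q$, and we get a good reduction.
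\end{proof}

\begin{lemma}\label{lem:end2}
Suppose that $u\notin X$, that $t\in X$, and that $u$ has a neighbor outside $X\cup\{y\}$. Then $X$ has reserve $1$, and it has reserve $2$ if $d(c)=5$.
\end{lemma}
\begin{proof}
Omit $cy$ and $cu$ when forming $X^+$. Then $t$ is outer, and $c$ is a corner if $d(c)=5$. A crown avoiding $w$ is a crown of $G-y-u$. It is not a crown of $G-y$, so it contains a neighbor of $u$. It misses another one, contrary to Lemma~\ref{lem:shared}. So we can peel.
\end{proof}

\begin{lemma}\label{lem:private}
Let $z\in C$ have degree $5$ and private neighbor $p$. Then $p$ does not split $G-z$. If all outer vertices have degree $5$, and every neighbor of $C$ in $N(p)$ is adjacent to $z$, then $N[p]$ does not split $G$.
\end{lemma}
\begin{proof}
In either case the parts would satisfy~\eqref{eq:three}, so both meet $C$. Name them so that $c\in P$ and $y\in Q$ are consecutive on $C$ and their shared neighbor $u$ lies in $Q$.

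Let $d(c)=5$. The private neighbor of $c$ lies in $P$ or in $Q$. If it lies in $Q$, Lemma~\ref{lem:end1} gives reserves $1$ for $P$ and $2$ for $Q$. If it lies in $P$, Lemmas~\ref{lem:end2} and~\ref{lem:end1} give reserves $2$ and $1$, unless $y$ is the only neighbor of $u$ in $Q$. In that case $\{u,y\}$ is a crown of $G[Q]$ with $\gamma(\{u,y\})=5$, so $Q$ has reserve $5$.

Let $d(c)=6$, so that we are in the first case. Each part contains a shared neighbor of $z$, and so $P$ has reserve $1$. Omit $cy$ and the edges from $z$ to $Q$ when forming $Q^+$. A crown avoiding $w$ would show that $z$ splits the $(0,1)$-position $G-c$, which gives a good reduction. So $Q$ has reserve $2$.
\end{proof}

Write $C=\cdots z_{-1}z_0z_1\cdots$, and let $s_i$ be the shared neighbor of $z_i$ and $z_{i+1}$. If $d(s_i)=5$, let $t_i$ be the neighbor of $s_i$ that lies on no face with $z_i$ or $z_{i+1}$. If $d(z_i)=5$, let $p_i$ be its private neighbor. The \emph{word} of $z_i$ is then $(d(s_{i-1}),d(p_i),d(s_i))$, and $n_i$ is the sum of the word minus $18$. The following rules hold, as do their mirror images.
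\begin{itemize}
\item[(W1)] If $d(p_i)=d(z_{i+1})=5$, then $d(s_i)=5$.
\item[(W2)] If $d(s_{i-1})=d(s_i)=5$, then $d(p_i)=5$.
\end{itemize}
Indeed, if a rule fails, delete $z_i$ and then $s_i$ or $p_i$, respectively. The second step does not split, by Lemmas~\ref{lem:shared} and~\ref{lem:private}. We get type $(-2,2)$ and two nonadjacent corners.

\subsection{Forbidden degree sequences}

In this subsection $\ell(G)\ge100$.

\begin{lemma}\label{lem:ear}
Let a step $\D$ or $\T$ split a position $H$. Suppose that the first three outer vertices on each side of the deleted set are vertices of $G$. If on some side all three lie in $C$, suppose also that the step is $\D(x)$ for a vertex $x$ of $G$. Then no part $P$ has $\ex(P)=1$ and $\gamma_H(P)=0$. Consequently, the total type is not $(0,2)$.
\end{lemma}
\begin{proof}
Suppose $P$ is such a part, with outer vertices $c_1,c_2,c_3$ starting at the deleted set. By (P), they lie in $C$. So $\gamma(P)=0$, and $P$ does not have reserve $1$. Peeling $P$ in $G$ shows that $P^+$ is a state of excess and slack $0$, with outer cycle $wc_1c_2c_3$. By Lemma~\ref{lem:end1}, the shared neighbors at the two ends of $c_1c_2c_3$ are not in $P$.

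Use the notation of Lemma~\ref{lem:end2} with $c=c_1$. If $x=y$, then $u$ lies in the other part and has a neighbor there. If $x\ne y$, then $y$ was removed earlier, so $t'$ is removed or outer in $H$, and $t'\notin P$. In both cases Lemma~\ref{lem:end2} shows that $t\notin P$. By Lemma~\ref{lem:end1}, $d(c_1)=6$, and $c_1$ has degree $4$ in $P^+$.

Now delete $c_2$ from $P^+$. This cannot split a state of excess $0$. If $d(c_2)=6$, then $c_1$ becomes a corner. If $d(c_2)=5$, then $d(c_3)=5$, and both $c_1$ and $c_3$ become corners. Either way $P^+$ has a reduction of gain $1$, which is impossible.

For the last claim, \eqref{eq:split} shows that a reduction of type $(0,2)$ without such a part is good.
\end{proof}

We write $5^j$ for $j$ consecutive entries $5$.

\begin{lemma}\label{lem:pattern}
Let $H$ be a $(0,1)$-position or a plain $(0,2)$-position. Then $H$ has no corner, and its outer cycle has no path on at most $50$ vertices with degree sequence $(4,5^{2j+1},4)$ or $(4,5^{2j},6)$, where $j\ge0$. A $(0,1)$-position also has no outer vertex of degree at least $7$ and no sequence $(4,4,4)$.
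\end{lemma}
\begin{proof}
Corners, large degrees and $(4,4,4)$ are excluded by Lemmas~\ref{lem:corner}, \ref{lem:del} and~\ref{lem:444}. Let $H$ have height $h$, and let $x_0x_1\dots$ be a path with one of the other two sequences. Delete $x_1,x_3,\dots$ in turn. After $f$ successful deletions of vertices of degree $5$, we have a $(-f,h+f)$-position $H'$ with corners $x_0,x_2,\dots,x_{2f-2}$. If all deletions succeed, or one sheds, the corners raise the gain to $1$.

So suppose $x_{2f+1}$ splits $H'$. Peeling the parts and reducing the $f$ corners gives gain $0$. Some member, say from $Q$, violates the definition of a good reduction. Let $P$ contain $i$ of the corners and $a$ outer vertices. By~\eqref{eq:split}, this member has slack at most $\sigma(G)-(\gamma_{H'}(P)-i)$ and excess at most $\ex(G)+h+i-\ex(P)$. Since $\gamma_{H'}(P)\ge i$, we get
\[3\ex(P)=a+i\qquad\text{and}\qquad1\le\ex(P)\le h+i-1.\]
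Each deletion added three outer vertices, so $a\ge4i+1$ if $i\ge1$. Hence $h=2$, and $(i,a,\ex(P))$ is $(0,3,1)$ or $(1,5,2)$.

The first case contradicts Lemma~\ref{lem:ear}. In the second, the corner $b$ is the last outer vertex of $P$, so $N[b]\cap P$ is a clique of at most three vertices. Then $P\setminus N[b]$ has a connected complement, excess $1$, and three outer vertices, at most one of them in $C$. This contradicts Lemma~\ref{lem:inner}(b).
\end{proof}

\subsection{Outer vertices of degree five}

\begin{lemma}\label{lem:555}
If $z_{-6},\dots,z_6$ have degree $5$, then the word of $z_0$ is $(5,5,5)$.
\end{lemma}
\begin{proof}
We proceed in three stages. The conclusions about $z_0$ are also applied to its neighbors, which the hypothesis allows.

\smallskip\noindent\emph{Stage 1: $n_0\le0$.}
By (W2) and symmetry, assume $d(s_{-1})\ge6$. The steps $\D(z_{-1})$, $\D(s_{-1})$, $\T(z_0)$ delete $N[z_0]$ and have total type $(n_0,2)$. The second step does not split, by Lemma~\ref{lem:shared}. If it sheds, the corner $z_0$ gives type $(0,1)$ with at least two members. So it yields a position $H$.

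Suppose the third step splits. The total type is $(d(s_{-1})-7,1)$, so $d(s_{-1})=6$, and by~\eqref{eq:split} it suffices to find one more unit of gain. The outer path of $H$ outside $N[z_0]$ starts at $z_2$, and ends with its only four vertices not in $C$. If both parts meet $C$, then the part containing $z_2$ has none of these four. It has reserve $1$ by Lemmas~\ref{lem:end1} and~\ref{lem:end2}, with $c=z_2$ and $y=z_1$. If a part $P$ misses $C$, then $\gamma_H(P)\ge1$ by (P), and we use it as a scrap.

So the third step does not split, and $n_0\le0$. Moreover, if $n_0=0$, then $\ell(G)\ge100$ and $G-N[z_0]$ is a plain $(0,2)$-position. In $G-N[z_0]$, the consecutive outer vertices $z_2,s_1,p_1$ have degrees $4$, $d(s_1)-1$, $d(p_1)-2$. The same holds symmetrically for $z_{-2},s_{-2},p_{-1}$.

\smallskip\noindent\emph{Stage 2: $n_0\le-1$.}
Suppose $n_0=0$, and first that $d(s_0)=5$. Since $G-N[z_0]$ has no corner, $d(p_1),d(t_0)\ge6$. By (W2), $d(s_1)\ge6$. As $n_1\le0$, Lemma~\ref{lem:pattern} excludes $d(p_1)=6$. So $z_1$ has word $(5,7,6)$ and $n_1=0$, and by symmetry $d(p_0)=7$.

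By Lemma~\ref{lem:private}, the steps $\D(z_0),\D(p_0)$ do not split. They do not shed either, since $s_0$ becomes a corner. In the resulting $(-1,2)$-position, the step $\T(s_0)$ has $\Sigma=4+7+(d(t_0)-1)\ge16$. It gives a good reduction whether or not it splits.

By (W1), the only remaining word with $n_0=0$ is $(6,6,6)$. Applying this to $z_1$ gives $d(p_1)=6$ and $d(s_1)\le6$, and Lemma~\ref{lem:pattern} gives $d(s_1)=5$. Thus both triples from Stage~1 have degrees $(4,4,4)$. By Lemma~\ref{lem:ear}, $s_1$ does not split $G-N[z_0]$. Deleting it and reducing two corners gives type $(0,1)$. There is only one member, and Lemma~\ref{lem:444}, applied to the other triple, gives a good reduction.

\smallskip\noindent\emph{Stage 3.}
By (W1), (W2) and symmetry, it remains to exclude the word $(6,6,5)$. In that case $z_{-1}$ has word $(5,6,6)$, and $z_1$ has word $(5,5,5)$ or $(5,6,6)$. The triple $\tau=(z_{-2},s_{-2},p_{-1})$ has degrees $(4,4,4)$ in $H=G-N[z_0]$. By Lemma~\ref{lem:444}, it suffices to find a reduction of gain $0$ whose members have excess at most $\ex(G)+1$, and contain $\tau$ in case of equality. For $\ell(G)<100$, only the gain matters.

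If the last step of Stage~1 sheds, it gives such a reduction, because the member containing $\tau$ has at least ten outer vertices and hence positive excess. So $H$ is a $(-1,2)$-position. If $d(p_1)=5$, the corner $p_1$ gives type $(0,1)$, as required. Otherwise, delete $s_1$. If this does not split, the corners $z_2$ and $p_1$ again give type $(0,1)$.

If it splits, the type is $(-1,2)$, and we need one more unit of gain. The outer path of $H$ outside $s_1$ starts at $z_2$ and ends with seven vertices not in $C$, the first two being $s_{-2}$ and $p_{-1}$. If both parts meet $C$, the part containing $z_2$ has reserve $1$ as in Stage~1. If a part $P$ misses $C$, then by (P) either $\gamma_H(P)\ge1$, or $P$ has exactly six outer vertices. In the last case $s_{-2}$ and $p_{-1}$ lie in different parts. One of them is separated from their common inner neighbor, so it becomes a corner.

Finally, by~\eqref{eq:split}, no member has excess above $\ex(G)+1$. A member attaining this value contains a whole part, while the other part has excess $1$. That other part has at most three outer vertices, so it misses $\tau$.
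\end{proof}

\begin{lemma}\label{lem:notall5}
Not all outer vertices have degree $5$.
\end{lemma}
\begin{proof}
Otherwise all words are $(5,5,5)$. The vertex $t_i$ is adjacent to $t_{i-1},p_i,s_i,p_{i+1},t_{i+1}$. It is not a shared or private vertex, since these have degree $5$.

We claim that $d(t_{i-1})+d(t_i)\ge12$ for some $i$. Every $t_i$ has degree at least $4$. If two of them coincide, that vertex has degree at least $8$, and the claim holds. Otherwise they form a cycle of length at least $5$, and all have degree at least $5$. If $d(t_i)=5$, then $t_{i-1}t_{i+1}$ is an edge. So $d(t_{i+1})\ge6$, and $d(t_{i+1})\ge7$ if also $d(t_{i+2})=5$. The claim follows.

By Lemma~\ref{lem:private}, $N[p_i]$ does not split $G$. It induces a wheel, so Lemma~\ref{lem:del} with $I=\{p_i\}$ gives type $(d(t_{i-1})+d(t_i)-14,\,2)$. The corners $z_{i-1}$ and $z_{i+1}$ improve this to $(0,0)$.
\end{proof}

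From now on $\ell(G)\ge100$. We use Lemma~\ref{lem:pattern} without further mention.

\begin{lemma}\label{lem:all6}
All outer vertices have degree $6$.
\end{lemma}
\begin{proof}
Otherwise, consider a \emph{run} $z_1,\dots,z_j$ of vertices of degree $5$ with $d(z_0)=d(z_{j+1})=6$. We \emph{sweep} it by performing $\D(z_0)$, and then $\D(z_{i+1}),\M(z_i)$ for odd $i<j$ in turn. If any of these steps fails, we get a good reduction. So after each pair of steps we have a $(0,1)$-position. In it, the merged vertex $a_i$ and $p_{i+1},s_{i+1},z_{i+2}$ are consecutive, with degrees
\[n_i+7,\quad d(p_{i+1})-1,\quad d(s_{i+1})-1,\quad d(z_{i+2})-1.\]
If $j\ge14$, Lemma~\ref{lem:555} gives $(4,4,4)$ for $i=7$. So all runs have at most $13$ vertices. The position $G-z_0$ now shows that all runs are even.

Sweeping from both ends gives $n_1,n_2\le-1$ and $d(s_0),d(s_2)\le6$. By (W1) and (W2), the word of $z_1$ and the reversed word of $z_2$ are among
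\[(5,5,5),\quad(6,5,5),\quad(6,6,5),\quad(5,6,6).\]
In the last two cases for $z_1$, the vertex $a_1$ has degree $6$, and deleting it gives the plain $(0,2)$-position $G-N[z_1]$.

Suppose $z_1$ has word $(5,6,6)$. In $G-z_0$, both $z_1$ and $s_0$ have degree $4$, so the next outer vertex $q$ has degree $5$. In $G-N[z_1]$ it has degree $4$. Beyond $q$, the degrees in the two positions agree up to and including the first one different from $5$. By parity, one of the positions has a forbidden sequence. Hence $d(s_1)=5$.

After the first pair of steps, $z_3$ either has degree $4$, or starts an odd number of $5$s followed by a $6$. So $p_2,s_2$ cannot have degrees $4,5$, either in this position or after deleting a vertex $a_1$ of degree $6$. Thus the word of $z_2$ is not $(5,5,6)$. The sweep from the other end shows in the same way that the word of $z_1$ is not $(6,5,5)$.

If $z_1$ has word $(6,6,5)$, then $d(p_2)\ne5$, as $a_1$ has degree $6$. So $z_2$ has word $(5,6,6)$, and deleting $a_1$ gives the degrees just excluded. Hence $z_1$ has word $(5,5,5)$. If $z_2$ has word $(5,6,6)$, the sweep from the other end gives $(4,6)$. So both words are $(5,5,5)$, and the first pair of steps gives $(4,4,4)$.
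\end{proof}

\subsection{Outer vertices of degree six}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
By Lemma~\ref{lem:all6}, each $z_i$ has four inner neighbors $s_{i-1},q_i,p_i,s_i$, in this order. Its \emph{word} is now the sequence of their degrees, and $n_i$ is the sum of the word minus $24$. The positions $G-z_i$ and $G-z_{i-1}-z_{i+1}$ show that $d(s_i)\le6$.

Suppose $d(s_{i-1})=6$. The steps $\D(z_{i-1})$, $\D(z_{i+1})$, $\D(s_{i-1})$, $\T(z_i)$ delete $N[z_i]$ and have total gain $n_i+1$. The last two do not split, by Lemma~\ref{lem:ear}. The third does not shed, since $z_i$ becomes a corner. Therefore, if $z_i$ has a shared neighbor of degree $6$ and $G-N[z_i]$ has $j$ pairwise nonadjacent corners, then
\begin{equation}\label{eq:six}
n_i+1+j\le0.
\end{equation}
The vertices $p_{i-1}$ and $q_{i+1}$ are such corners when they have degree $5$. If all shared vertices had degree $6$, summing~\eqref{eq:six} over $i$ would give a contradiction.

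So $d(s_i)=5$ for some $i$. Starting from $s_i$, the outer degrees in $G-z_i$ are
\[4,\quad d(p_i)-1,\quad d(q_i)-1,\quad d(s_{i-1})-1,\quad5,\quad6.\]
Hence the word of $z_i$ is $(6,6,5,5)$, $(5,6,6,5)$ or $(6,7,6,5)$. The last one violates~\eqref{eq:six}.

\smallskip
Suppose $z_0$ has word $(6,6,5,5)$. We claim that $q_1$ or $t_0$ has degree at most $5$. Otherwise $d(q_1)=6$, and $\D(z_0),\D(z_1),\M(s_0)$ give a $(0,1)$-position whose merged vertex has degree $d(t_0)$. So $d(t_0)=6$. Deleting the merged vertex leaves $q_0,s_{-1},z_{-1},z_{-2}$ with degrees $(4,5,5,6)$ in a plain $(0,2)$-position. This proves the claim, and so $q_1$ or $t_0$ is a corner of $G-N[z_0]$.

Let the neighbors of $s_{-1}$ be $z_{-1},z_0,q_0,u,v,p_{-1}$, in this order. By~\eqref{eq:six}, $d(u),d(p_{-1})\ge6$. The steps
\[\D(z_0),\ \D(q_0),\ \M(p_0),\ \D(z_{-1}),\ \M(s_{-1})\]
give a $(0,1)$-position with a merged vertex of degree $d(u)+d(v)+d(p_{-1})-11$. So $d(v)\le5$. If $d(s_{-2})=5$, then $z_{-1}$ has word $(5,5,6,6)$, and the mirror argument gives $d(v)\ge6$. Otherwise $n_{-1}\ge-1$, and $v$ is a corner of $G-N[z_{-1}]$, contrary to~\eqref{eq:six}.

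\smallskip
It follows that all words are $(5,6,6,5)$. The steps $\D(z_i),\D(z_{i+1}),\M(s_i)$ give the degrees $(4,5,d(t_i)+1,5,4)$, so $d(t_i)=5$ for all $i$. Let the remaining neighbors of $p_0$ be $t_0,u,v$, and those of $q_0$ be $v,u',t_{-1}$, in this order. After $\D(z_0),\D(p_0),\M(s_0)$, the vertices $s_{-1},q_0,v,u$ and the merged vertex have degrees
\[4,\quad4,\quad d(v)-1,\quad d(u)-1,\quad6.\]
This forces $d(v)=6$ and $d(u)=7$. By symmetry, $d(u')=7$.

Continue with $\D(v),\M(q_0)$. The new merged vertex $a$ has degree $4+5+6-9=6$, and it is followed by $z_{-1},z_{-2}$ of degrees $5,6$. Delete $z_{-2}$ to get a $(0,2)$-position. The three outer vertices on each side of $a$ are vertices of $G$, not all in $C$. By Lemma~\ref{lem:ear}, $a$ does not split this position. Deleting $a$ makes $z_{-1}$ a corner, so the total gain is $1$. This is the final contradiction.
\end{proof}

\section{Proofs}\label{sec:proofs}

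\begin{proof}[Proof of Theorem~\ref{thm:face}]
A smallest state of negative slack has at least five outer vertices, because its excess is nonnegative. By Theorem~\ref{thm:good}, it has a reduction of gain $0$, a contradiction. So all states have nonnegative slack. A prime plane graph is a state, whichever face is chosen as the outer one.
\end{proof}

For the tree-width bound we use layers, as in Baker's method~\cite{Bak}. In a state $H$, let $L_1$ be the set of outer vertices, let $B_i=L_1\cup\dots\cup L_i$, and let $L_{i+1}$ be the set of outer vertices of $H-B_i$. The vertices of $L_i$ have \emph{depth} $i$. Deletions and contractions do not increase depths.

Let $X$ be a solid set with no outer vertex, for example $V(H)\setminus B_i$ or a scrap. Lemma~\ref{lem:part} partitions $X$ additively into states, which we call its \emph{pieces}. Each piece $Y$ has positive excess, so $\ell(Y)\le3\ex(Y)+4\le7\ex(Y)$. Since $\ex(H-B_i)\le\ex(H)+|B_i|$, we obtain
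\begin{equation}\label{eq:ball}
|L_{i+1}|\le7(\ex(H)+|B_i|),\qquad\text{and so}\qquad|B_r|=O(\ex(H)+1)\text{ for fixed }r.
\end{equation}
For the same reason, every piece $Y$ of $H-B_i$ satisfies
\begin{equation}\label{eq:grow}
\sigma(Y)\le\sigma(H)+\ell(H)+3|B_i|-\tfrac37|L_{i+1}|.
\end{equation}

\begin{lemma}\label{lem:local}
There are absolute constants $a,r\ge2$ with the following property. Let $G$ be a state with $\ell(G)\ge5$ in which all vertices on nontriangular inner faces have depth at most $r$. Then $G$ has a good reduction such that:
\begin{itemize}
\item[(a)] its height is at most $a$, and its scraps have total excess at most $\sigma(G)/3+a$;
\item[(b)] its members and scraps are disjoint and cover all but at most $a$ vertices of $G$;
\item[(c)] no depth increases, and a vertex of depth greater than $r$ in a member lies on the same faces as in $G$.
\end{itemize}
\end{lemma}
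\begin{proof}
Each reduction in Section~\ref{sec:good} deletes or merges a bounded number of vertices and partitions the rest. For a scrap $X$, the term $3\ex(X)$ is dropped from a lower bound on $\sigma(G)$ whose other terms are bounded below by a constant. This gives (a) and (b).

Outside Lemma~\ref{lem:inner}, we only take minors. As the sets from Lemma~\ref{lem:part} are solid, every changed face of a member is incident with an outer vertex. So (c) holds there.

In Lemma~\ref{lem:inner}(a), draw the new edge from a vertex of least depth on the face. If that vertex is already adjacent to all others, draw any new edge. No depth increases. In Lemma~\ref{lem:inner}(b), $G'$ is a minor of $G$. We apply it only when $R$ contains an outer vertex of a position. Since $|R|\le7$, the vertices of $R$ and their neighbors have bounded depth, and we choose $r$ above this bound. In both cases, each component of $Z$ contains a vertex of depth at most $r$. Deleting it therefore creates a face whose vertices have depth at most $r$.
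\end{proof}

\begin{theorem}\label{thm:state}
Every near-triangulated state $G_0$ has tree-width $O(\ex(G_0)+1)$.
\end{theorem}
\begin{proof}
For a state $H$, let $U(H)$ be the set of its vertices of depth greater than $r$. Call $H$ a \emph{descendant} if these are vertices of $G_0$ and lie on the same faces as in $G_0$. For $U=U(H)$, the graph $G_0-U-N(U)$ has nonnegative excess, so $\ex(U)\le\ex(G_0)+|N(U)|$. Hence every descendant satisfies
\begin{equation}\label{eq:apriori}
\ex(H)\le\ex(U)+3|B_r(H)|\le\ex(G_0)+4|B_r(H)|.
\end{equation}

Let $\Phi(H)=\ex(H)+a\sigma(H)$ and $\lambda=\max(100,3a+5)$. Call $H$ \emph{short} if $\ell(H)<\lambda$. For a number $M=O(\ex(G_0)+1)$ chosen below, call a descendant \emph{admissible} if $\Phi(H)\le M$, or if it is short and $\Phi(H)\le M+a\lambda$. We replace each admissible $H$ by smaller admissible descendants $H_1,H_2,\dots$.

If $H$ is not short, take the members of the reduction from Lemma~\ref{lem:local} and the pieces of its scraps. As the reduction is good, the members satisfy $\Phi(H_i)\le\Phi(H)$. A piece $Y$ of a scrap has $\ex(Y)\le\sigma(H)/3+a\le\ex(H)+a$. Therefore $\Phi(Y)\le\Phi(H)+a(3a+5-\ell(Y))$, and $Y$ is admissible.

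If $H$ is short and $|L_{i+1}|\ge20(|B_i|+\lambda)$ for some $i<r$, take the pieces of $H-B_i$. By~\eqref{eq:grow}, they have $\Phi\le\Phi(H)-a\lambda\le M$.

If $H$ is short and there is no such $i$, then $|B_r|$ is bounded by an absolute constant. Take the pieces of $H-B_1$. By~\eqref{eq:apriori}, they have excess at most $\ex(G_0)+O(1)$. Choose $M$ so that all states of such excess, including $G_0$, have $\Phi\le M$.

In all three cases $\sum_i(\ex(H_i)+1)=O(\ex(H)+1)$. The sets $U(H_i)$ are disjoint, pairwise nonadjacent subsets of $U(H)$. Let
\[S=\bigl(U(H)\cup N(U(H))\bigr)\setminus\bigcup_iU(H_i).\]
This set contains every $N(U(H_i))$. Apart from at most $a$ vertices, it lies in $B_r(H)\cup\bigcup_iB_r(H_i)$. So $|S|=O(\ex(G_0)+1)$ by~\eqref{eq:ball}.

By induction, the subgraph of $G_0$ induced by $U(H)\cup N(U(H))$ has a tree decomposition with bags of this size whose root bag contains $N(U(H))$. Indeed, take $S$ as the root bag and attach the decompositions for the $H_i$. For $H=G_0$, adding the bag $B_r(G_0)$ completes the proof.
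\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Let $T_0$ be a maximal plane graph obtained from $G$ by adding edges. Given $T_i$, let $Z_i$ be a minimal connected solid crown of $T_i$, and let $e_i=\ex(T_i[Z_i])$. If $Z_i=V(T_i)$, stop. Otherwise contract $Z_i$ to a vertex and add edges to obtain a maximal plane graph $T_{i+1}$.

We claim that $\sum_i(e_i+1)\le\ex(G)+1$. Each vertex of $T_i$ represents a set $X\subseteq V(G)$. We maintain an independent set $I_X\subseteq X$ with $N_G(I_X)\subseteq X$, which is empty for singletons. Since $G$ is prime, $\alpha(G[X])\ge|I_X|+1$. An independent set $J$ of $T_i$ thus gives an independent set of $G$ of size $|J|+\sum_X|I_X|$: use the larger sets for $X\in J$, and $I_X$ elsewhere. When $Z_i$ is contracted, define its set in this way from an independent set witnessing that $Z_i$ is a crown.

The sum $F=\sum_X(4|I_X|-|X|+1)$ starts at $0$, and grows by $e_i+1$ when $Z_i$ is contracted. At all times, $\ex(G)\ge F+\ex(T_i)$. The claim follows.

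By minimality, $T_i[Z_i]$ satisfies (S2). So Lemma~\ref{lem:part} partitions it into states, each a near-triangulation or a graph on at most two vertices. If there are several, each has positive excess, by Lemma~\ref{lem:pos} and minimality. Hence they have at most $7e_i+4$ outer vertices in total. After deleting these from $T_i$, every component is a subgraph of one of these states or of $T_{i+1}$. By Theorem~\ref{thm:state}, $\tw(T_i)\le\tw(T_{i+1})+O(e_i+1)$, where the first term is absent at the last stage. Summing over $i$ proves the theorem.
\end{proof}

\section{The Algorithm}\label{sec:alg}

We use three known algorithms. For fixed $c$, one can test in linear time whether the tree-width is at most $c$, and find a decomposition if it is~\cite{Bod}. In time $2^{O(p)}n$, one can either certify that the tree-width exceeds $p$, or find a decomposition of width at most $5p+4$~\cite{BDD}. Given a decomposition of width $p$, the independence number can be computed in time $2^{O(p)}n$~\cite{Nie}.

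\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must decide whether $\ex(G)\ge k$. Let $c$ be the constant of Theorem~\ref{thm:tw}. For each set $S$ of at most four vertices, let $U$ be the union of the components of $G-S$ of tree-width at most $c$. If $U\ne\emptyset$ and $\alpha(U\cup S)=\alpha(U)$, then $U\cup S$ is a crown. In that case, delete it and subtract its excess from $k$. Applying this rule exhaustively takes time $O(n^6)$ and never increases $k$. If $k\le0$, answer ``yes''.

We claim that if the rule does not apply and $\ex(G)<k$, then $\tw(G)\le(c+14)k$. Fix an embedding and an additive partition of $G$ into prime parts. The parts are connected. They form a rooted forest, in which the parent of a part is the innermost part that contains it in an inner face.

A leaf $Y$ is solid. Suppose $\ex(Y)=0$. By Theorem~\ref{thm:face}, its set $S$ of outer vertices has size at most $4$. The proof of Lemma~\ref{lem:pos} gives $\alpha(Y\setminus S)=\alpha(Y)$. By Theorem~\ref{thm:tw}, $Y\setminus S$ is a union of components of $G-S$ of tree-width at most $c$. So the rule applies to $S$, a contradiction.

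Hence all leaves have positive excess. There are therefore fewer than $k$ roots, and every part has fewer than $k$ children. By Theorem~\ref{thm:face}, the children of a part have at most $7k$ outer vertices in total, and so do the roots. Take a tree decomposition of each part of width at most $ck$. Add to all its bags the at most $4k$ outer vertices of that part, and the outer vertices of its children. Join these decompositions along the forest, with one more bag for the outer vertices of the roots. An edge between different parts joins outer vertices of siblings or of roots, or joins an outer vertex of a part to its parent. So we have a tree decomposition of $G$, and the claim holds.

Run the approximation algorithm with $p=(c+14)k$. If the tree-width exceeds $p$, answer ``yes''. Otherwise, compute $\alpha(G)$ by dynamic programming.
\end{proof}

\section{Discussion}

We have shown that the decision problem above $n/4$ is fixed-parameter tractable for all planar graphs. Under the Exponential Time Hypothesis, planar independent set cannot be solved in time $2^{o(\sqrt n)}$~\cite{CFK}, so the dependence on $k$ cannot be $2^{o(\sqrt k)}$. This leaves a gap. Do prime planar graphs have tree-width $O(\sqrt{\ex(G)+1})$? Does the problem have a polynomial kernel?

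When the answer is ``no'', the algorithm can return a maximum independent set. When it answers ``yes'' because the tree-width is large, it produces no set. So we do not settle the search version of the problem, as formulated in~\cite[Open Problem~5]{GM}. Making the reductions of Section~\ref{sec:good} algorithmic seems the natural way to do so.

\end{document}
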